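\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\scT}{\mathscr T}
\newcommand{\fT}{\mathfrak T}
\newcommand{\ES}{\mathrm{ES}}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathbf e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\title{On the classification of mean curvature flow translators with prescribed blow-down}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S\subset\RR^n$ be a closed embedded self-shrinker of index $I$. We classify the ends of all finite entropy translators that have $S\times\RR$ as one of their blow-downs. The blow-down is unique, and this remains true when $S$ is asymptotically conical. Up to an exponentially small error, an end is determined by a class of ancient flows coming out of $S$ and a point of $\RR^I$, and every such pair belongs to a complete translator. In ambient dimension at most $7$, each end carries only finitely many stable translators, and a mountain pass translator lies between any two disjoint minimizing ones. If moreover $S$ is not a homology sphere, there are ends shared by two strictly stable translators and a third of Morse index one. These results answer several questions of Sun and Wang.
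\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$, and use coordinates $(x,z)$ on $\RR^{n+1}=\RR^n\times\RR$. This paper concerns the classification of \textbf{translators}, the hypersurfaces with $\vec H=\partial_z^\perp$. They move by vertical translation under mean curvature flow and are the basic models of type II singularities. They are also the critical points of
\[ \I[\Sigma]=\int_\Sigma e^z\,d\mathscr H^n. \]
We allow singularities: a translator is an integral $n$-varifold that is stationary for $\I$. It is \textbf{smooth} if it is a properly embedded hypersurface with multiplicity one.

The \textbf{blow-downs} of a finite entropy translator $\Sigma$ are the subsequential limits of $R^{-1/2}(\Sigma-R\partial_z)$ as $R\to\infty$. Ilmanen \cite{Ilm94} showed that they are cylinders $S\times\RR$ over self-shrinkers, and asked to what extent $S$ determines $\Sigma$. If $S$ is the round sphere, $\Sigma$ is the bowl soliton \cite{Her20,CHHW22}. The case of round cylinders is covered by Bamler--Lai \cite{BL25}.

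For an arbitrary closed $S$ of index $I$, Sun and Wang \cite{SW} constructed an $I$-parameter family of $\I$-minimizing translators, and described all ends that approach $S\times\RR$ at a polynomial rate. They also discovered \textbf{fattening}: when $S$ is the Angenent torus, two disjoint minimizers can be exponentially asymptotic to each other. They raised the following problems.
\begin{enumerate}[(1)]
\item Is the blow-down unique when $S$ is closed or asymptotically conical \cite[\S2.3]{SW}?
\item Is the rate always polynomial, at least for integrable $S$ \cite[Remark 3.5]{SW}?
\item Does their construction give all translators asymptotic to $S\times\RR$ \cite[\S1.2]{SW}?
\item Must a fattened region contain an unstable translator or be foliated by stable ones \cite[Conjecture 5.8]{SW}?
\end{enumerate}
We address all four. Let $\fT(S)$ be the set of finite entropy translators having $S\times\RR$, with multiplicity one, as one of their blow-downs.

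\begin{Thm}\label{T1}
Let $S\subset\RR^n$ be a smooth embedded self-shrinker that is closed or smoothly asymptotically conical. Then $S\times\RR$ is the only blow-down of any $\Sigma\in\fT(S)$.
\end{Thm}

\subsection{Translating ends}
Apart from Section \ref{S3}, $S$ will be closed, with outward normal $\nu$. Let
\[ L=\Delta_S-\tfrac12x\cdot\nabla+|A_S|^2+\tfrac12. \]
Let $I$ be the number of negative eigenvalues of $-L$, counted with multiplicity, and let $\mu_1\le-1$ be the lowest one. Put $s=\log z$, and for a small function $u(x,s)$ define
\[ \ES[u]=\{(e^{s/2}(x+u\nu),e^s)\}. \]

Consider the ancient rescaled mean curvature flows that converge smoothly to $S$ as $\tau=-s\to-\infty$, written as graphs $v(x,s)$ over $S$. Call two of them \textbf{equivalent} if their difference decays exponentially in $s$. Let $\mathcal A(S)$ be the set of equivalence classes. The class of $v=0$ is the \textbf{trivial class}.

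\begin{Thm}\label{T2}
For each $\alpha\in\mathcal A(S)$ there is a family of functions $\{u_{\alpha,\xi}\}_{\xi\in\RR^I}$, polynomial in $\xi$, with the following properties.
\begin{enumerate}[(i)]
\item Every $\Sigma\in\fT(S)$ agrees outside a compact set with some $\ES[u]$, and $|u-u_{\alpha,\xi}|\le Cz^{\mu_1-1}$ for exactly one pair $(\alpha,\xi)$. We call this pair the \textbf{end} of $\Sigma$.
\item Two translators have the same end if and only if $|u-u'|\le C_\beta e^{-\beta z}$ for all $\beta<1$.
\item Every pair $(\alpha,\xi)$ is the end of an $\I$-minimizing boundary in $\fT(S)$.
\item For fixed $\alpha$ and compact $\Xi\subset\RR^I$, the translators with ends in $\{\alpha\}\times\Xi$ form a compact set of varifolds.
\end{enumerate}
If $S$ is integrable, then $\mathcal A(S)$ consists of the trivial class only.
\end{Thm}

No rate of convergence, stability or regularity is assumed. The polynomially asymptotic ends of \cite{SW} are those with trivial $\alpha$. The theorem shows that every end has a polynomial rate exactly when no ancient flow comes out of $S$ more slowly than exponentially.

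The proof treats the slices of a translator as a perturbed parabolic flow, and solves the equation up to an error of lower order than $z^{\mu_1}$. Below that order the maximum principle takes over. The linear theory is the one used by Choi--Mantoulidis \cite{CM22} for ancient flows. A parametrization by successive Jacobi fields appears, for flows by powers of the Gauss curvature, in \cite{CCK}.

\subsection{Complete translators}
We next study the translators with a given end. A stable translator is \textbf{strictly stable} if it has no exponentially decaying Jacobi field. A smooth translator is a \textbf{saddle} if it has Morse index one, or if it is stable and the Lyapunov--Schmidt reduction of $\I$ has a strict local maximum there (see Section \ref{S51}). In both cases, arbitrarily small compactly supported deformations decrease $\I$.

\begin{Thm}\label{T3}
Suppose $n\le6$.
\begin{enumerate}[(i)]
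\item Only finitely many smooth stable translators in $\fT(S)$ have a given end.
\item Let $A,B\in\fT(S)$ be disjoint smooth translators with the same end, each of them $\I$-minimizing or strictly stable. Then the open region between them contains a saddle with that end.
\end{enumerate}
\end{Thm}

So for $n\le6$ a fattened region always contains a translator that is not a local minimizer, and it is never foliated by stable translators with the given end. Part (ii) is the counterpart of the mountain pass theorem of Bernstein--Wang \cite{BW22} for self-expanders, with no nondegeneracy assumption on the minimizers. Part (i) follows an idea of Tomi \cite{Tom73}. Our handling of degenerate critical points follows Song \cite{Son23}.

\subsection{Fattening phenomena}
Fattening is forced by topology alone, without symmetry. Below, $\ee\in\RR^I$ is the direction of the first eigenfunction, and $\alpha$ is trivial and omitted.

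\begin{Thm}\label{T4}
Suppose $3\le n\le6$ and $S$ is not an integral homology sphere. For every $\xi\in\RR^I$ there is $a_0\in\RR$ such that two disjoint $\I$-minimizing translators have the end $\xi+a_0\ee$. For almost every $a$ near $a_0$, the end $\xi+a\ee$ carries two strictly stable translators, at least one of them not minimizing, and a third translator of Morse index exactly one.
\end{Thm}

In particular the answer to (3) is negative. By \cite{Bre16}, the theorem applies to every closed embedded shrinker in $\RR^3$ other than the round sphere.

Some things are not proved here. Problem (4) is settled only for $n\le6$, and with ``unstable'' meaning saddle: at an exceptional end we do not exclude a saddle whose second variation is degenerate. We also do not address \cite[Conjecture 4.6]{SW}, on realizing these translators as singularities of closed flows.

\subsection{Organization of the paper}
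Section \ref{S2} collects background. Theorems \ref{T1}, \ref{T2}, \ref{T3} and \ref{T4} are proved in Sections \ref{S3}, \ref{S4}, \ref{S5} and \ref{S6}, respectively.

\section{Preliminaries}\label{S2}

\subsection{Blow-downs}
Write $F[M]=(4\pi)^{-k/2}\int_Me^{-|x|^2/4}$ for the Gaussian area of a $k$-varifold. The entropy $\lambda[M]$ is the supremum of $F$ over translates and dilates of $M$. A translator $\Sigma$ defines the Brakke flows
\[ \Sigma^s(t)=e^{-s/2}(\Sigma+te^s\partial_z). \]
We use two standard facts.
\begin{enumerate}[(A)]
\item If $\lambda[\Sigma]<\infty$, every sequence $s_j\to\infty$ has a subsequence along which $\Sigma^{s_j}$ converges to a Brakke flow that equals $\sqrt{-t}\,\Gamma\times\RR$ for $t<0$. Here $\Gamma$ is a shrinking varifold with $F[\Gamma]=\lambda[\Sigma]$. See \cite{Ilm94} and \cite[Corollary 2.4]{SW}.
\item These flows are unit-regular, by Allard's theorem. So if a sequence of them with bounded entropy converges, the convergence is smooth near each spacetime point where the limit has Gaussian density one. Near a point of density zero the flows are eventually empty. See \cite{Whi05,ScW20}.
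\end{enumerate}

\subsection{Slices}
We identify a translator with its support when convenient. Put
\[ \Sigma_z=\{x:(x,z)\in\Sigma\},\qquad S_s=e^{-s/2}\Sigma_{e^s}. \]

\begin{Lem}\label{Lslice}
Let $\Sigma\subset\{z\le\rho\}$ be closed, and suppose that in $\{z<\rho\}$ it is the support of a translator.
\begin{enumerate}[(i)]
\item $\dist(x_0,\Sigma_z)^2\ge\dist(x_0,\Sigma_\rho)^2-3n(\rho-z)$ for all $x_0\in\RR^n$ and $z\le\rho$.
\item If $\Sigma$ is compact, then $|x|^2-z$ attains its maximum over $\Sigma$ at height $\rho$.
\end{enumerate}
\end{Lem}
\begin{proof}
If $\operatorname{tr}_PD^2f+\partial_zf>0$ for all hyperplanes $P$, then $f$ has no local maximum on the support of a translator \cite{Whi10}. Apply this to $3nz-|x-x_0|^2$, whose superlevel sets in $\{z\le\rho\}$ are compact, and to $|x|^2-z$.
\end{proof}

In particular, every component of a smooth translator is unbounded above.

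\subsection{The translator equation}
Suppose the slices $\Sigma_z$ are smooth, with unit normal $\nu$, mean curvature $H_z=\Div\nu$, and normal speed $U$ with respect to $z$. The normal of $\Sigma$ is $\nn=(\nu,-U)/\sqrt{1+U^2}$, and its \textbf{weighted mean curvature} is
\[ \Div\nn+\langle\partial_z,\nn\rangle=\frac1{\sqrt{1+U^2}}\Big(H_z-U-\frac{\partial_z^\perp U}{1+U^2}\Big), \]
where $\partial_z^\perp$ differentiates along normal trajectories. Let $W$ be the normal speed of $S_s$ with respect to $s$, and let $\phi=H-\frac12\langle x,\nu\rangle$ on $S_s$. Then $U=z^{-1/2}(W+\frac12\langle x,\nu\rangle)$, so the translator equation reads
\begin{equation}\label{Eslice}
W=\phi-\frac{z^{1/2}\,\partial_z^\perp U}{1+U^2}.
\end{equation}

For $\Sigma=\ES[u]$ with $S$ closed, this becomes
\begin{equation}\label{ET}
\scT(u):=\partial_su+\cM(u)+e^{-s}\mathcal Q(u)=0.
\end{equation}
Here $\partial_su+\cM(u)=0$ is the rescaled mean curvature flow in the time $-s$. The operator $\cM$ involves only $x$-derivatives, $\cM(0)=0$, and $\cM'(0)=L$. The term $\mathcal Q$ is a smooth function of $x$, $e^{-s}$ and the $2$-jet of $u$ in $(x,s)$, defined whenever $|u|$ is small. The coefficient of $\partial_s^2u$ in $\mathcal Q$ is $(1+U^2)^{-1}$.

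Since $\scT(u)$ is a negative multiple of the weighted mean curvature, $\scT$ is elliptic. By the maximum principle \cite{Whi10}, a translator cannot touch $\ES[u]$ from inside where $\scT(u)<0$, nor from outside where $\scT(u)>0$.

For functions of $(x,s)$, the symbols $O(e^{\gamma s})$ and $o(1)$ always include \emph{all derivatives}. By interpolation, if $w=O(1)$ and $|w|\le Ce^{\gamma s}$ with $\gamma<0$, then $w=O(e^{\gamma's})$ for every $\gamma'>\gamma$.

\section{Uniqueness of the Blow-down}\label{S3}

In this section $S$ is closed or asymptotically conical, and $\|\cdot\|$ is the Gaussian $L^2$ norm. We need the \L ojasiewicz--Simon inequality in the following form. There are $\ell\in\mathbb N$, $\eta,C>0$ and $\theta\in(0,\frac12]$ such that, if
\begin{equation}\label{Esmall}
|\nabla^ku|\le\eta(1+|x|)^{1-k}\quad\text{on }S,\qquad 0\le k\le\ell,
\end{equation}
then the normal graph $M$ of $u$ satisfies
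\begin{equation}\label{ELS}
|F[M]-F[S]|^{1-\theta}\le C\|\phi_M\|.
\end{equation}
For closed $S$ see \cite{Sim83,Sch14}. For asymptotically conical $S$ this is a special case of Chodosh--Schulze \cite[Theorem 8.1]{CS21}: such a graph has bounded entropy, satisfies their core graphical hypothesis, and has infinite rough conical scale.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $d(s)$ be the distance from $\Sigma^s(-1)$ to $S\times\RR$, in a metric for weak convergence of measures. It is continuous in $s$.

\textbf{Step 1.} The flow $\sqrt{-t}\,S\times\RR$ has Gaussian density $0$ or $1$ at every point of the compact set
\[ P=\{\tfrac14\le|x|^2-t\le4,\ t\le0,\ |z|\le1\}. \]
So by (A) and (B), if $\epsilon$ is small, $s\ge1/\epsilon$ and $d(s)\le\epsilon$, then $\Sigma^s$ is as close as we wish to this flow in $C^{\ell+2}$ on $P$.

The point $(x,0,t)$ of $\Sigma^s$ corresponds to the point $(e^{s/2}x,-te^s)$ of $\Sigma$. Suppose $d\le\epsilon$ on $[\sigma,\sigma']$, with $\sigma\ge1/\epsilon$. Then in the region $\{z>0,\ e^\sigma\le|x|^2+z\le e^{\sigma'}\}$, the slices $\Sigma_z$ are close to $\sqrt z\,S$ at the scale $(|x|^2+z)^{1/2}$. In particular $|\partial_z^\perp U|\le Cz^{-3/2}$ there.

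Thus for $s\in[\sigma,\sigma']$, the part of $S_s$ in $\{1+|x|^2\le e^{\sigma'-s}\}$ is the graph of a function $u$ satisfying \eqref{Esmall}, with a constant as small as we wish. By \eqref{Eslice}, $|W-\phi|\le Ce^{-s}$ on it.

\textbf{Step 2.} Choose $s_j\to\infty$ with $d(s_j)\to0$. The limit flow is self-similar, so there are $L_j\to\infty$ with $d\le\epsilon$ on $[s_j,s_j+L_j]$. Let $\sigma_j\ge1/\epsilon$ be the least number with $d\le\epsilon$ on $[\sigma_j,s_j]$. If $\sigma_j$ has a bounded subsequence for every small $\epsilon$, then $d(s)\to0$ and we are done. So suppose $\sigma_j\to\infty$. Then $d(\sigma_j)=\epsilon$.

For $s\in[\sigma_j,s_j]$ put
\[ \varrho_1=e^{-s},\qquad\varrho_2=e^{s-s_j-L_j},\qquad r=\tfrac14\varrho_2^{-1/2}. \]
Let $\hat u=\chi(|x|/r)u$, where the cutoff $\chi$ is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $\hat S_s$ be its graph, with associated quantities $\hat W$ and $\hat\phi$. Then \eqref{ELS} applies to $\hat S_s$. Where $|x|\ge r$ we have $|\hat W|+|\hat\phi|\le C|x|$, and the Gaussian weight gives
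\[ \|\hat W-\hat\phi\|\le C(\varrho_1+\varrho_2). \]

For a large constant $K$ define $E=F[\hat S_s]-F[S]+K(\varrho_2^2-\varrho_1^2)$. Since $\frac d{ds}F[\hat S_s]=\langle\hat\phi,\hat W\rangle$ and $2(1-\theta)\ge1$,
\begin{equation}\label{EE}
E'\ge c\,(\|\hat\phi\|+\varrho_1+\varrho_2)^2,\qquad |E|^{1-\theta}\le C(\|\hat\phi\|+\varrho_1+\varrho_2).
\end{equation}
Hence $\frac d{ds}\big(\operatorname{sgn}(E)|E|^\theta\big)\ge c\|\hat W\|$, and
\begin{equation}\label{Elength}
\int_{\sigma_j}^{s_j}\|\hat W\|\,ds\le C\big(|E(\sigma_j)|^\theta+|E(s_j)|^\theta\big).
\end{equation}

Pass to a subsequence such that $\Sigma^{\sigma_j}(-1)\to\Gamma\times\RR$. By Step 1, $\hat S_{\sigma_j}\to\Gamma$ in $C^1_{loc}$. By (A), $F[\Gamma]=\lambda[\Sigma]=F[S]$. So the right side of \eqref{Elength} tends to zero. Therefore $\hat u(\sigma_j)-\hat u(s_j)\to0$ in $L^2_{loc}$, and $\Gamma=S$. This contradicts $d(\sigma_j)=\epsilon$.
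\end{proof}

\begin{Cor}\label{Cend}
Let $S$ be closed and $\Sigma\in\fT(S)$. Outside a compact set, $\Sigma=\ES[u]$ with $u=o(1)$. If $S$ is integrable, then $u=O(e^{-\epsilon s})$ for some $\epsilon>0$.
\end{Cor}
\begin{proof}
For closed $S$, every limit flow has density zero at the points with $t\ge0$ and $(x,t)\ne0$. So Step 1 applies on $\{\frac14\le|x|^2+|t|\le4,\ |z|\le1\}$, with any number of derivatives. This gives the first assertion.

Now \eqref{EE} holds for all large $s$, with no cutoff and with $\varrho_2=0$, and $E$ increases to $0$. If $S$ is integrable, the reduced Gaussian area is constant and one can take $\theta=\frac12$ \cite{AS88,Sim83}. Then $E'\ge c|E|$, so $E$ decays exponentially. By \eqref{Elength}, so does $u$.
\end{proof}

\section{Moduli Space of Translating Ends}\label{S4}

Let $\psi_1>0$ be the first eigenfunction of $-L$, normalized by $\min\psi_1=1$. Fix $\delta\in(0,\frac12)$ such that $-L$ has no eigenvalue in $[-\delta,0)$ or in $(\mu_1,\mu_1+\delta]$, and such that no $\gamma_k:=-(k+1)\delta$ is an eigenvalue. Fix $m$ with $\gamma_m<\mu_1-2$.

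\subsection{Approximate ends}
For $v=o(1)$ let $P_v=\partial_s+\cM'(v)$.

\begin{Lem}\label{Llin}
\begin{enumerate}[(i)]
\item Suppose $\gamma$ is not an eigenvalue and $s_0$ is large. On the space of functions that are $O(e^{\gamma s})$ on $S\times[s_0,\infty)$, the operator $P_v$ has a linear right inverse. The dimension of its kernel is the number of eigenvalues below $\gamma$.
\item If $u=o(1)$ and $\scT(u)=0$, there is an ancient flow $v$ with $u-v=O(e^{-\delta s})$. Its class $\alpha$ is determined by $u$, and the same estimate holds for every $v\in\alpha$.
\end{enumerate}
\end{Lem}
\begin{proof}
Use parabolic H\"older norms on the sets $S\times[\sigma,\sigma+1]$, weighted by $e^{-\gamma\sigma}$. For $P_0$ the equation splits into the modes $w_j'-\mu_jw_j=f_j$. Integrate from infinity if $\mu_j>\gamma$, and from $s_0$ if $\mu_j<\gamma$. With the Schauder estimates, this shows that $w$ is determined by $P_0w$ and the modes of $w(s_0)$ below $\gamma$, and that these can be prescribed freely. The bounds are independent of $s_0$; compare \cite[\S3]{CM22}. For large $s_0$, $P_v-P_0$ has small norm, so the same holds for $P_v$. Higher derivatives are controlled by interior estimates. This proves (i).

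For (ii), we solve for $w=v-u$ the equation
\[ P_0w=e^{-s}\mathcal Q(u)-\big(\cM(u+w)-\cM(u)-Lw\big) \]
in the unit ball for the weight $\gamma=-\delta$. For large $s_0$ the first term is small and the second has a small Lipschitz constant, so the contraction principle applies.

Finally, let $v$ be any ancient flow with $w=u-v=O(e^{-\epsilon s})$. Then $P_vw=O(e^{-s}+e^{-2\epsilon s})$. By (i), the kernel of $P_v$ is the same for all weights in $[-\delta,0)$. So $\epsilon$ improves to $\min(2\epsilon,\delta)$, and we iterate.
\end{proof}

Fix a representative $v$ of each class $\alpha$. Let $G_k$ and $\cK_k$ be the right inverse and the kernel of $P_v$ for the weight $\gamma_k$, where $0\le k\le m$. Then $\dim\cK_0=I$ and $\cK_m=0$. Choose complements $\cK_k=Z_k\oplus\cK_{k+1}$, and identify $\RR^I$ with $\bigoplus_{k<m}Z_k$.

Let $\scT^\sharp(w)$ be the Taylor polynomial of degree $m$ of $\scT(v+w)$ in the $2$-jet of $w$. If $w,w'=O(e^{-\delta s})$ and $w-w'=O(e^{\gamma s})$, then
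\begin{equation}\label{Etaylor}
\begin{split}
\scT^\sharp(w)&=\scT(v+w)+O(e^{\gamma_ms}),\\
\scT^\sharp(w)-\scT^\sharp(w')&=P_v(w-w')+O(e^{(\gamma-\delta)s}).
\end{split}
\end{equation}
For $\xi=(\xi_k)$ define
\begin{equation}\label{Erec}
w^0=0,\qquad w^{k+1}=w^k-G_k\scT^\sharp(w^k)+\xi_k,\qquad u_{\alpha,\xi}=v+w^m.
\end{equation}
We have $\scT^\sharp(0)=O(e^{-s})$, so \eqref{Etaylor} gives $\scT^\sharp(w^k)=O(e^{\gamma_ks})$ by induction. Thus $u_{\alpha,\xi}$ is well defined and polynomial in $\xi$, and
\begin{equation}\label{Eapprox}
u_{\alpha,\xi}-v=O(e^{-\delta s}),\qquad\scT(u_{\alpha,\xi})=O(e^{\gamma_ms}),
\end{equation}
locally uniformly in $\xi$.

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Take $u$ from Corollary \ref{Cend} and $\alpha$ from Lemma \ref{Llin}. Extend $w=u-v$ smoothly to $s\ge s_0$. Then $\scT^\sharp(w)=O(e^{\gamma_ms})$.

Suppose $\xi_0,\dots,\xi_{k-1}$ have been chosen so that $w-w^k=O(e^{\gamma_ks})$. Put $y=w-w^k+G_k\scT^\sharp(w^k)$. By \eqref{Etaylor}, $P_vy=O(e^{\gamma_{k+1}s})$, so $y-G_{k+1}P_vy\in\cK_k$. Let $\xi_k$ be its component in $Z_k$. Then $w-w^{k+1}=O(e^{\gamma_{k+1}s})$. After $m$ steps,
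\begin{equation}\label{Eclass}
u-u_{\alpha,\xi}=O(e^{\gamma_ms}).
\end{equation}

For uniqueness, suppose $|u_{\alpha,\xi}-u_{\alpha',\xi'}|\le Ce^{(\mu_1-1)s}$. By \eqref{Eapprox} and interpolation, $\alpha=\alpha'$. If $k$ is the first index with $\xi_k\ne\xi_k'$, then
\begin{equation}\label{Ediff}
u_{\alpha,\xi}-u_{\alpha,\xi'}=\xi_k-\xi_k'+O(e^{\gamma_{k+1}s}).
\end{equation}
Since $Z_k\ne0$, we have $\gamma_{k+1}>\mu_1-1$. So $|\xi_k-\xi_k'|\le Ce^{\gamma_{k+1}s}$, and interior estimates give $\xi_k-\xi_k'\in\cK_{k+1}$. This is a contradiction.
\end{proof}

\subsection{Exponential decay}
Let $u,u'=o(1)$ solve \eqref{ET}. Their difference solves a linear elliptic equation $\cD w=0$, where $\cD$ is the average of $\scT'$ over the segment from $u'$ to $u$. The following comparison argument is as in \cite[\S3.5]{SW}.

\begin{Lem}\label{Lexp}
Let $\gamma<\mu_1$ and $0<\beta<1$. There is $s_1$, depending on $u,u'$ only through their $o(1)$ bounds, with the following property. If $\cD w=0$ and $e^{-\gamma s}|w|\to0$, then
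\[ |w|\le Ce^{-\beta z}\sup_S|w(\cdot,s_1)|\qquad\text{for }s\ge s_1. \]
If in addition $w>0$ at $s=s_1$, then $w>0$ for $s\ge s_1$.
\end{Lem}
\begin{proof}
By the structure of \eqref{ET}, as $s\to\infty$,
\begin{equation}\label{Esuper}
\frac{\cD(e^{\gamma s}\psi_1)}{e^{\gamma s}\psi_1}\to\gamma-\mu_1<0,\qquad
\frac{\cD(e^{-\beta z}\psi_1)}{z\,e^{-\beta z}\psi_1}\to\beta^2-\beta<0.
\end{equation}
Compare $\pm w$ with $Ce^{-\beta z}\psi_1+\epsilon e^{\gamma s}\psi_1$ and let $\epsilon\to0$. Positivity follows in the same way, using the strong maximum principle.
\end{proof}

Together with \eqref{Eclass} and the uniqueness in (i), this proves Theorem \ref{T2}(ii).

\subsection{Confinement, existence and compactness}
Fix $\alpha$ and write $u_\xi=u_{\alpha,\xi}$. Let $\xi$ range over a compact set, and put $\gamma=\mu_1-1$. The next lemma replaces the blow-down argument used in \cite{SW}, following \cite{Cha97}, and does not require minimality.

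\begin{Lem}\label{Lconf}
There are $s_1$ and $K$ with the following property. Suppose that either $\Sigma\in\fT(S)$ has the end $(\alpha,\xi)$, or $\Sigma\subset\{z\le e^\sigma\}$ is a compact translator with boundary whose top slice is the slice of $\ES[u_\xi]$ at $s=\sigma>s_1$. Then for $s\ge s_1$, $\Sigma$ lies between the hypersurfaces $\ES[u_\xi\pm Ke^{\gamma s}\psi_1]$. Its part below height $e^{s_1}$ lies in a fixed ball.
\end{Lem}
\begin{proof}
Let $\mathcal U_\eta$ be the $\eta$-neighborhood of $S$. For $N\ge-\gamma$ and $s\ge\rho$ put
\[ b_\rho=\big(e^{\gamma s}+4\eta e^{-N(s-\rho)}\big)\psi_1. \]
Then $(\partial_s+L)b_\rho\le-b_\rho$. Since $\cM$ contains no $s$-derivatives, \eqref{Eapprox} gives
\[ \pm\scT(u_\xi\pm b_\rho)\le(-1+C\eta+\epsilon_\rho)\,b_\rho, \]
where $C$ is independent of $N$, and $\epsilon_\rho\to0$ as $\rho\to\infty$ for fixed $N$.

We now choose the constants in order. Fix $\eta$ small. By Lemma \ref{Lslice}(i) there is $\kappa=\kappa(S,\eta)>0$ such that
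\[ S_\rho\subset\mathcal U_\eta\quad\Longrightarrow\quad S_s\subset\mathcal U_{2\eta}\ \text{ for }\rho-2\kappa\le s\le\rho. \]
Fix $N$ with $4e^{-N\kappa}\max\psi_1<\frac12$. Fix $\rho_0$ such that $\pm\scT(u_\xi\pm b_\rho)<0$ for $\rho\ge\rho_0$, and $|u_\xi|+e^{\gamma s}\psi_1<\eta/2$ for $s\ge\rho_0$.

\textbf{Claim.} If $\rho\ge\rho_0+2\kappa$ and $S_s\subset\mathcal U_\eta$ for all $s\ge\rho$, then for every $\rho'\ge\rho-2\kappa$ the set $\Sigma\cap\{s\ge\rho'\}$ lies strictly between $\ES[u_\xi\pm b_{\rho'}]$.

This holds for large $\rho'$, by \eqref{Eclass} or because the set is empty. Decrease $\rho'$. A first contact cannot occur at $s=\rho'$, where $b_{\rho'}\ge4\eta$ and $S_s\subset\mathcal U_{2\eta}$. It cannot occur at infinity or on the top slice, where $\Sigma$ lies strictly between $\ES[u_\xi\pm e^{\gamma s}\psi_1]$. An interior contact is excluded by the maximum principle. This proves the claim.

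By the choice of $N$, the claim with $\rho'=\rho-2\kappa$ gives $S_s\subset\mathcal U_\eta$ for all $s\ge\rho-\kappa$. The hypothesis of the claim holds for large $\rho$ in the first case, and for $\rho=\sigma$ in the second. Iterating, we reach its conclusion for some $\rho'\le\rho_0+\kappa$. Take $s_1=\rho_0+2\kappa$, and note that $b_{\rho'}\le Ke^{\gamma s}\psi_1$. The last assertion follows from Lemma \ref{Lslice}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(iii)]
For large $\sigma$, minimize $\I$ among integral currents spanning the slice of $\ES[u_\xi]$ at $s=\sigma$; see \cite[\S3]{Ilm94}. This can be done in a compact region $\{z\le e^\sigma,\ |x|^2-z\le C\}$, whose faces are strict barriers. Together with the flat region enclosed by the slice, the minimizer bounds a set $\Omega_\sigma$. By Lemma \ref{Lconf}, for $s_1\le s<\sigma$ this set contains the points inside the inner barrier and no point outside the outer barrier.

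A subsequential limit $\Omega$ has the same property and has $\I$-minimizing boundary $\Sigma$. The Euclidean distance between the barriers tends to zero as $z\to\infty$. So translates of $\Omega$ by diverging points of $\Sigma$ subconverge to half-spaces, and by the regularity theory of minimizing boundaries they converge smoothly. Hence, outside a compact set, $\Sigma$ is a graph over $\ES[u_\xi]$ whose height and slope tend to zero. It follows that $\Sigma$ has bounded area ratios and that $\Sigma\in\fT(S)$. By (i), its end is $(\alpha,\xi)$.
\end{proof}

In particular, every class $\alpha$ occurs. So the last assertion of Theorem \ref{T2} follows from Corollary \ref{Cend}.

\begin{proof}[Proof of Theorem \ref{T2}(iv)]
We first show that $d(s)\to0$ uniformly for these translators. Otherwise, for some small $\epsilon$ there are $\Sigma_j$ and $\sigma_j\to\infty$ with $d_j(\sigma_j)=\epsilon$ and $d_j\le\epsilon$ on $[\sigma_j,\infty)$. By (A), all $\Sigma_j$ have entropy $F[S]$. So $\Sigma_j^{\sigma_j}$ subconverges to a Brakke flow with entropy at most $F[S]$. By Lemma \ref{Lconf}, for $t<0$ it is supported in $\sqrt{-t}\,S\times\RR$.

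By the constancy theorem, almost every time slice is an integer multiple of this hypersurface. The multiple is at most one by the entropy bound. It is nonzero for $t<-1$, because $d_j\le\epsilon$. So the limit has density one on its support at $t=-1$. Then (B) gives $d_j(\sigma_j)\to0$, a contradiction.

By (B) and Lemma \ref{Lconf}, we conclude:
\begin{equation}\label{Eunif}
\text{above a fixed height all these translators are graphs $\ES[u]$, with $u=o(1)$ uniformly.}
\end{equation}
Now let $\xi_j\to\xi$. By Allard's compactness theorem, $\Sigma_j$ subconverges to a translator of finite entropy. The limit inherits \eqref{Eunif} and the conclusion of Lemma \ref{Lconf}. So it lies in $\fT(S)$ and has the end $(\alpha,\xi)$.
\end{proof}

\section{Stable Translators and Mountain Passes}\label{S5}

From now on $n\le6$, and all translators considered are smooth and belong to $\fT(S)$. Such a $\Sigma$ is connected and bounds an \textbf{inner region} $\Omega_\Sigma$, with outward normal $\nn$. It has bounded geometry, and its second fundamental form $A_\Sigma$ tends to zero at infinity. Put
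\[ \vartheta(\Sigma)=\int_{\Omega_\Sigma}e^{-|x|^2-z^2}. \]

We use Sharp's compactness theorem \cite{Sha17}, whose proof is local. In these dimensions, embedded minimal hypersurfaces with bounded index and locally bounded area subconverge to a smooth embedded one, possibly with multiplicity, and the index does not increase. Our limits are connected and have multiplicity one at infinity. So they have multiplicity one, and the convergence is smooth by Allard's theorem.

By Lemma \ref{Lexp} and \eqref{Eunif}, translators with the same end are normal graphs over one another above a fixed height. The graph functions and their derivatives are uniformly bounded by $C\varepsilon$, where
\[ \varepsilon=e^{-9z/10}. \]

\subsection{Local structure}\label{S51}
Let $\omega=e^{-2z/3}$ and $X^k=\omega\,C^{k,1/2}(\Sigma)$. Let $\cH(w)$ be the weighted mean curvature of the normal graph of $w$. Then $\cH\colon X^2\to X^0$ is real analytic near $0$, and $\cH'(0)=-\cJ$, where
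\[ \cJ=\Delta_\Sigma+\langle\partial_z,\nabla\,\cdot\,\rangle+|A_\Sigma|^2. \]
We have $\cJ e^{-\beta z}=(\beta^2|\nabla z|^2-\beta+|A_\Sigma|^2)e^{-\beta z}$. So outside a compact set $K$, both $\omega$ and $e^{-z/2}$ satisfy $\cJ f\le-f/5$. By the maximum principle, $\cJ$ becomes invertible after subtracting a large compactly supported potential. Thus $\cJ\colon X^2\to X^0$ is Fredholm of index zero. Note also that $X^2\subset H^1(e^z)$.

\begin{Lem}\label{Lcurve}
Let $\Sigma$ be stable and $p_0\in\Sigma$. There is an analytic curve $t\mapsto(w_t,c(t))\in X^2\times\RR$, defined for small $|t|$ and starting at the origin, with
\[ \cH(w_t)=c(t)\,\omega,\qquad w_t(p_0)=t. \]
It contains every small solution of $\cH(w)=0$, and it has the following properties.
\begin{enumerate}[(i)]
\item $c'(0)\ge0$. Equality holds exactly when $\ker\cJ\ne0$, and then $\dot w_0$ spans $\ker\cJ$.
\item If $c'(t)\ge0$, then $\dot w_t>0$. If $c'(t)>0$, then $\dot w_t/\omega$ has a positive lower bound, locally uniformly in $t$.
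\item If $c(t)=0$ and $c'(t)\ge0$, then the graph of $w_t$ is a stable translator with the same end.
\end{enumerate}
\end{Lem}
\begin{proof}
Suppose $0\ne\varphi\in\ker\cJ$. By stability, $|\varphi|$ minimizes the second variation form and so is a solution. Hence $\varphi$ has a strict sign and spans the kernel. If instead $\ker\cJ=0$, solve $-\cJ\varphi=\omega$. Testing with the negative part of $\varphi$ gives $\varphi\ge0$, and then $\varphi>0$.

In both cases the map $(w,c)\mapsto(-\cJ w-c\omega,\,w(p_0))$ is injective. In the first case one sees this by pairing with $\varphi e^z$. The map has index zero, so it is invertible. The analytic implicit function theorem gives the curve, with $\dot w_0=\varphi/\varphi(p_0)$. This proves (i).

For small $t$ we have $\dot w_t>0$ on $K$, and $\cH'(w_t)\dot w_t=c'(t)\omega$. Outside $K$ we have $\cH'(w_t)e^{-z/2}>0$ and $|\cH'(w_t)\omega|\le C\omega$. So (ii) follows from the maximum principle on $\Sigma\setminus K$. In (iii), $\dot w_t$ gives a positive supersolution of the Jacobi equation, which implies stability.
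\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(i)]
The stable translators with a given end form a compact set. Convergence in this set is convergence in $X^2$, since $\varepsilon=o(\omega)$. Let $Z$ be the compact subset of non-isolated points.

If $\Sigma\in Z$, then $c\equiv0$ by analyticity. Whenever $c\equiv0$, Lemma \ref{Lcurve} shows that the graphs of $w_t$ belong to $Z$, and that $\vartheta$ strictly increases along them. So $\vartheta$ has no maximum on $Z$. Therefore $Z$ is empty, and the set is finite.
\end{proof}

The proof also shows that $c\not\equiv0$ for every stable $\Sigma$. We call the outer side of $\Sigma$ \textbf{contracting} if $c(t)>0$ for small $t>0$, and the inner side contracting if $c(t)<0$ for small $t<0$. A side that is not contracting is \textbf{expanding}. A saddle is a translator of index one, or a stable translator with two expanding sides.

Let $E(w)$ be the integral over $\Sigma$ of the difference between the weighted area elements of the graph of $w$ and of $\Sigma$. The integrand is $O(w^2+|\nabla w|^2)e^z$. The derivative of the reduced functional $E(w_t)$ is $c(t)$ times a factor close to $\int\omega\dot w_0e^z>0$. So on an expanding side $E(w_t)<0$, and this inequality survives a distant cutoff. Hence minimizing translators have two contracting sides. So do strictly stable ones, since for them $c'(0)>0$.

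\subsection{Min-max}
We use the following local form of the Almgren--Pitts theorem. Let $M^{n+1}$ be a compact connected oriented Riemannian manifold, $2\le n\le6$, with minimal boundary $A\sqcup B$. A sweepout is a continuous family of cycles $[A]+\partial[\Omega_t]$ with $\Omega_0=\emptyset$ and $\Omega_1=M$. The width $\mathbf L$ is the infimum over sweepouts of the maximal mass.

\emph{If $\mathbf L>\max(|A|,|B|)$, there is a stationary integral varifold of mass $\mathbf L$ whose support is a closed smooth embedded minimal hypersurface in $M$ of index at most one.}

The support may contain boundary components. For bumpy metrics with mean convex boundary this is \cite[Theorem 9]{Son17}, which rests on \cite{MN12,Zho15,MN16}; see also \cite[Appendix B]{Son23}. The stated form follows by approximating the metric and applying \cite{Sha17}.

\begin{Prop}\label{Pmp}
Let $A,B$ be stable translators with the same end, with $A\subset\Omega_B$. Suppose the outer side of $A$ and the inner side of $B$ are contracting. Then a translator of index at most one, with the same end, lies strictly between them.
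\end{Prop}
\begin{proof}
Let $\cR$ be the closed region between $A$ and $B$. Far out we use Fermi coordinates $p+y\nn(p)$ over $A$. Write $\pi$ for the projection to $p$, and $\zeta=z(p)$. There $\cR=\{0\le y\le h(p)\}$ with $|h|_{C^2}\le C\varepsilon$, and the Euclidean metric is $dy^2+g_y$.

For a translator $\Gamma\subset\cR$ with the same end, let $\mathcal E(\Gamma)$ be the limit as $\rho\to\infty$ of $\I[\Gamma]-\I[A]$, computed after removing $\{\zeta>\rho\}$ from both. The limit exists because $\varepsilon^2e^z$ is integrable on $A$.

\textbf{Step 1. Closing up the region.} Let $R$ be large. Identify $A\cap\{R-3\le\zeta\le R\}$ with a product, by the flow of $\nabla\zeta/|\nabla\zeta|^2$. Over $R-2\le\zeta\le R-1$, interpolate with a fixed cutoff
\begin{itemize}
\item from $g_y$ to a product metric independent of $y$;
\item from the exponent $z$ of the weight to the constant $R$;
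\item from $h$ to the constant $e^{-9R/10}$.
\end{itemize}
Keep the new data for $R-1\le\zeta\le R$. Add to the exponent a term $q(p)y$, supported in the interpolation zone, so that $\{y=0\}$ has zero weighted mean curvature. Call the resulting metric and exponent $\bar g$ and $f$. They have bounded geometry and bounded derivatives, uniformly in $R$.

The weighted mean curvature of $\{y=h\}$ is now $O(\varepsilon)$ in the interpolation zone and zero elsewhere. Cancel it by adding to $f$ a function $f_1$ that is supported in a thin layer along $\{y=h\}$, vanishes there, and has the required normal derivative. We can arrange $|f_1|\le\varepsilon^2$ and $|\nabla f_1|\le C\varepsilon$.

Double along $\zeta=R$. With the metric $e^{2(f+f_1)/n}\bar g$, this gives a compact manifold $M_R$ with minimal boundary $A_R\sqcup B_R$. Areas, masses and $\Div$ will refer to the weight $e^{f+f_1}$. Lengths and gradients will refer to $\bar g$.

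Since $A_R$ is minimal, the area element of a leaf $\{y=\mathrm{const}\}$ is $1+O(\varepsilon^2)$ times that of $A_R$. The same holds for any graph in $M_R$ with gradient $O(\varepsilon)$. The integrals of $\varepsilon^2$ over $A_R$ are bounded, with uniformly small tails. In particular, $|B_R|-|A_R|\to2\mathcal E(B)$.

\textbf{Step 2. The width.} We claim there are $c_1,C>0$ such that, for large $R$,
\begin{equation}\label{Ewidth}
\max(|A_R|,|B_R|)+c_1\le\mathbf L_R\le|A_R|+C.
\end{equation}
For the upper bound, use the level sets of a Morse function that equals $y/h$ for large $\zeta$ and is independent of $R$ elsewhere.

For the lower bound, take the curve $w_t$ of $A$. By analyticity, $c>0$ and $c'>0$ on some interval $(0,t_0]$. So the graphs of $w_t$, $0\le t\le t_0$, form a foliation whose unit normal $\nn_t$ satisfies $\Div\nn_t=c(t)\omega$. Let $K_t$ be the closure of the part of $\cR$ outside the leaf $t$. For $t>0$ it is compact, by Lemma \ref{Lcurve}(ii) and $h=o(\omega)$. If $t_0$ is small, it has interior points.

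Put $Y=\chi(t)\nn_t$, extended by zero on $K_{t_0}$. Here $\chi$ is nonincreasing, equals $1$ on $[0,t_0/4]$, vanishes near $t_0$, and satisfies $\chi(t_0/2)<1$. Since $K_{t_0/4}$ is compact, we can take $|\chi'|$ so small on $[0,3t_0/4]$ that $\Div Y\ge0$ outside $K_{3t_0/4}$. Choose $t_1\in(t_0/2,3t_0/4)$ whose leaf is transverse to $B$. Then $D=K_{t_1}$ is a compact Lipschitz domain, and
\[ |Y|\le1-c_0\ \text{ on }D,\qquad\Div Y\ge-C\ \text{ on }D,\qquad\Div Y\ge0\ \text{ off }D. \]

Transfer $Y$ and $D$ to both halves of $M_R$. Interpolate $Y$ to $\partial_y$ over $R-4\le\zeta\le R-3$, and continue it as $\partial_y$. On $\{\zeta\ge R-4\}$ we then have $\Div Y\ge-Ce^{-2R/3}$. This set has weighted volume at most $CR^ne^{R/10}$, so the total error tends to zero.

Let $T=[A_R]+\partial[\Omega]$, and suppose $\mathsf v=\operatorname{vol}(\Omega\cap D)$ is small. The divergence theorem and the relative isoperimetric inequality in $D$ give
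\[ \mathbf M(T)\ge|A_R|+\int_\Omega\Div Y+c_0\|T\|(\operatorname{int}D)\ge|A_R|+c\,\mathsf v^{n/(n+1)}-C\mathsf v-o(1). \]
Every sweepout attains each small value of $\mathsf v$. So $\mathbf L_R\ge|A_R|+c_1$. The same argument applies to $B_R$, with the complement of $\Omega$ and the field $-\partial_y$. There is one further error, of relative size $O(\varepsilon^2)$ on $B_R\cap\{\zeta\ge R-4\}$, and it also tends to zero. This proves \eqref{Ewidth}.

\textbf{Step 3. The min-max varifold has one sheet.} Let $V_R$ be the varifold given by the min-max theorem. Its mean curvature in $\bar g$ is uniformly bounded. Fix $r$ small and then $\zeta_0$ large. For $\zeta(p)\ge\zeta_0$, let $B_r(p)$ be the ball in $A_R$ and put $Q_r(p)=\pi^{-1}(B_r(p))$. We need two facts.

\emph{(a) If $V_R$ misses $Q_{r/2}(p)$, then it misses $Q_r(p)$.} Let $\mathsf d=\dist(p,\pi(\cdot))$ and $\Psi=e^{-\Lambda\mathsf d^2}+\Lambda^2y^2$. On the support of $V_R$ we have $|\nabla\mathsf d|^2+|\nabla y|^2\ge\frac12$ for the tangential gradients. So where $r/2\le\mathsf d\le2r$,
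\[ \Delta\Psi\ge e^{-\Lambda\mathsf d^2}\big(\tfrac12\Lambda^2r^2-C\Lambda\big)-C\Lambda^2y>0, \]
provided $\Lambda$ is large and then $\zeta_0$ is large. Thus the maximum of $\Psi$ on the support in $\{\mathsf d\le2r\}$ is attained at $\mathsf d=2r$. It is at most $e^{-4\Lambda r^2}+\Lambda^2\max h^2<e^{-\Lambda r^2}$, which proves (a).

\emph{(b) If $V_R$ meets $Q_{r/2}(p)$ and $\|V_R\|(Q_r(p))\le\frac32|B_r(p)|$, then over $B_{r/2}(p)$ it is one graph, with multiplicity one and small gradient.} Indeed, as $\zeta(p)\to\infty$ the region $Q_r(p)$ collapses to a disc. By Allard's compactness theorem and the constancy theorem, any limit of the varifolds is an integer multiple of that disc. The multiple is nonzero by monotonicity, and at most one by hypothesis. Allard's regularity theorem gives (b).

The set $\{\zeta\ge\zeta_0\}\subset A_R$ is connected, and closed translators do not exist. So by (a), $V_R$ meets every $Q_{r/2}(p)$. Since $\mathbf L_R\le|A_R|+C$ and $|A_R|\to\infty$, Fubini's theorem gives one point $p$ at which the mass hypothesis of (b) holds.

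Hence some component of the support projects with odd degree onto $\{\zeta\ge\zeta_0\}$, and so meets every fiber. By the area formula, $\|V_R\|(\pi^{-1}O)\ge|O|-C$ for every Borel subset $O$ of this part of $A_R$. Applying this to complements and using \eqref{Ewidth}, we get
\[ \|V_R\|(\pi^{-1}O)\le|O|+C,\qquad\|V_R\|\big(M_R\setminus\{\zeta\ge\zeta_0\}\big)\le C. \]
As $|B_r(p)|\ge ce^{\zeta(p)}$, fact (b) now applies at all $p$ with $\zeta(p)\ge\zeta_1$, where $\zeta_1$ is independent of $R$.

So $V_R$ is a connected hypersurface of multiplicity one, and over $\{\zeta\ge\zeta_1\}$ it is the graph of a function $0\le w_R\le h$. Its weighted mean curvature for the exponent $f$ is $O(|\nabla f_1|)=O(\varepsilon)$. Interior $W^{2,p}$ estimates give $|\nabla w_R|\le C\varepsilon$.

\textbf{Step 4. The limit.} Let $R\to\infty$. The two halves of $V_R$ subconverge smoothly to translators $\Gamma^1,\Gamma^2\subset\cR$ of index at most one, with the same end as $A$. By the gradient bound, no area is lost at infinity:
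\[ \mathbf L_R-|A_R|\to\mathcal E(\Gamma^1)+\mathcal E(\Gamma^2). \]
By \eqref{Ewidth}, one of them satisfies $\mathcal E(\Gamma)>\max(0,\mathcal E(B))$. So it is neither $A$ nor $B$. By the strong maximum principle, it lies strictly between them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
Suitably ordered, $(A,B)$ satisfies the hypotheses of Proposition \ref{Pmp}. By part (i), only finitely many pairs in the closed region between $A$ and $B$ do so. Choose one, $(A',B')$, whose region is minimal under inclusion, and let $\Gamma$ be given by the proposition.

If $\Gamma$ is not stable, it has index one. If $\Gamma$ is stable and has a contracting side, then $(\Gamma,B')$ or $(A',\Gamma)$ contradicts minimality. So $\Gamma$ is a saddle.
\end{proof}

\section{Topology and Fattening}\label{S6}

Take $\alpha$ trivial, with $v=0$. Let $k$ be such that $\gamma_{k+1}<\mu_1<\gamma_k$. By the choice of $\delta$, the space $Z_k$ is spanned by $\ee=e^{\mu_1s}\psi_1$. Fix $\xi$. By \eqref{Ediff},
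\begin{equation}\label{Eline}
u_{\xi+a\ee}-u_{\xi+a'\ee}=(a-a')\ee+O(e^{\gamma_{k+1}s}).
\end{equation}
In view of Lemma \ref{Lexp}, the ends $\xi+a\ee$ are the one-sided deformations of \cite{SW}. We refer to $\xi+a\ee$ as the end $a$.

We use \cite[Theorem 4.3]{SW}, which states the following. The space $\RR^{n+1}$ is a disjoint union of closed sets $T_a$, $a\in\RR$, where $T_a$ contains all $\I$-minimizing translators with the end $a$. Either $T_a$ is one such translator, or it \textbf{fattens}: it has nonempty interior and is bounded by two disjoint ones. Only countably many $T_a$ can fatten, since their interiors are disjoint.

\begin{Prop}\label{Pfat}
If no $T_a$ fattens, then $T_0$ is contractible and $S$ is a homology sphere.
\end{Prop}
\begin{proof}
Limits of minimizers are minimizers. So by Theorem \ref{T2}(iv), $T_a$ depends continuously on $a$ in $C^\infty_{loc}$. Given $M$, take $z_1$ large and let $T_a'=T_a\cap\{z\le z_1\}$. By \eqref{Eunif}, the $T_a'$ with $|a|\le M$ form an isotopy of compact manifolds with boundary $S$. They are pairwise disjoint, so their union is homeomorphic to $T_0'\times[-M,M]$.

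By invariance of domain, the interiors of these unions exhaust $\RR^{n+1}$ as $M,z_1\to\infty$. Any sphere in $T_0$ bounds a disc in $\RR^{n+1}$. This disc lies in one of the unions, and so it can be projected into $T_0$. Thus $T_0$, and hence $T_0'$, is contractible. By Lefschetz duality, $S\cong\partial T_0'$ is a homology sphere.
\end{proof}

\begin{Lem}\label{Lpersist}
Let $A$ be stable, with the end $a_0$ and two contracting sides. For $a$ near $a_0$ there are stable translators with the end $a$ that converge to $A$ as $a\to a_0$.
\end{Lem}
\begin{proof}
It suffices to treat a subsequence of any given sequence $a_j\to a_0$. By Theorem \ref{T2}, we may choose translators with the ends $a_j$ that converge to a translator with the end $a_0$. Let $u_j$, $u_\infty$ and $u_A$ be the graph functions of their ends and of the end of $A$. Modify $A$ by replacing $u_A$ with $u_A+\chi(u_j-u_\infty)$, where the cutoff $\chi$ equals $1$ for large $s$.

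The result is the normal graph of a function $k_j$ over $A$. By Lemma \ref{Lconf} and \eqref{Eline}, $|k_j|\le Cz^{\mu_1+1/2}$, so $k_j\to0$ in $C^{2,1/2}(A)$. Since $u_A-u_\infty$ decays exponentially, $|\cH(k_j)|_{C^1}\le C\varepsilon$. Hence $\cH(k_j)\to0$ in $X^0$, and $\cH(k_j+\cdot\,)\to\cH$ in $C^1$ near $0\in X^2$.

The implicit function theorem now gives curves as in Lemma \ref{Lcurve}, with $c_j\to c$ in $C^1$. Since $c(-t)<0<c(t)$ for small $t>0$, there are $t_j\to0$ with $c_j(t_j)=0$ and $c_j'(t_j)\ge0$. As in Lemma \ref{Lcurve}(iii), the corresponding graphs are stable translators. They have the ends $a_j$.
\end{proof}

\begin{Lem}\label{Lsard}
For almost every $a$, all stable translators with the end $a$ are strictly stable.
\end{Lem}
\begin{proof}
Let $\Gamma$ be stable with $\ker\cJ=\RR\varphi$ and $\varphi>0$. Let $\Gamma_j\ne\Gamma_j'$ be stable translators converging to $\Gamma$, with ends $a_j,a_j'$ converging to that of $\Gamma$.

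\textbf{Claim.} For large $j$ we have $\vartheta(\Gamma_j)\ne\vartheta(\Gamma_j')$, and $|a_j-a_j'|=o\big(|\vartheta(\Gamma_j)-\vartheta(\Gamma_j')|\big)$.

On compact sets, write both translators as normal graphs over $\Gamma$, and let $w_j$ be the difference. On the end, let $u_j,u_j'$ be their graph functions, and $\cD_j(u_j-u_j')=0$ the corresponding linear equation. For a fixed large $z_1$ put
\[ d_j=|a_j-a_j'|+\sup_{\{z\le z_1\}}|w_j|. \]
It is positive by Lemma \ref{Lexp}.

By Lemma \ref{Lconf}, \eqref{Eunif} and interpolation, $u_j,u_j'=O(e^{-\delta s})$ uniformly. So $|\cD_j\ee|\le Ce^{(\mu_1-\delta)s}$. Fix $\gamma\in(\gamma_{k+1},\mu_1)$. By \eqref{Eline}, we may compare with the supersolution $e^{\gamma s}\psi_1$ from \eqref{Esuper}. This gives
\begin{equation}\label{Equot}
|u_j-u_j'-(a_j-a_j')\ee|\le Cd_je^{\gamma s}.
\end{equation}
After passing to a subsequence, $w_j/d_j$ converges to a Jacobi field $J$ on $\Gamma$, and $(a_j-a_j')/d_j\to\kappa$. They do not both vanish.

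Suppose $\kappa\ne0$. By \eqref{Equot}, $\kappa J\ge cz^{\mu_1+1/2}$ near infinity, whereas $\varphi$ decays exponentially. So $\kappa J/\varphi$ tends to $+\infty$ and attains a minimum. This contradicts the strong maximum principle.

Hence $\kappa=0$. By \eqref{Equot} and the proof of Lemma \ref{Lexp}, $J$ decays exponentially, so it is a nonzero multiple of $\varphi$. By dominated convergence,
\[ \frac{\vartheta(\Gamma_j)-\vartheta(\Gamma_j')}{d_j}\to\int_\Gamma J\,e^{-|x|^2-z^2}\ne0. \]
This proves the claim.

By the claim, $\vartheta$ is injective on a compact neighborhood of $\Gamma$ among the stable translators with ends on our line. On this neighborhood, $a$ is therefore a function of $\vartheta$ defined on a compact subset of $\RR$. Again by the claim, its derivative vanishes at every translator that is not strictly stable. The values of $a$ at such points form a null set. Countably many such neighborhoods cover all the degenerate stable translators.
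\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By Proposition \ref{Pfat}, some $T_{a_0}$ fattens. Its two boundary components are minimizing, so all their sides are contracting. By Lemma \ref{Lpersist}, for $a$ near $a_0$ there are stable translators $A_a$ and $B_a$ close to them, with the end $a$. They are disjoint on a fixed large compact set. By the positivity statement in Lemma \ref{Lexp}, they are disjoint everywhere.

Discard the null set of Lemma \ref{Lsard} and the countably many $a$ for which $T_a$ fattens. For the remaining $a$, both $A_a$ and $B_a$ are strictly stable, and at most one of them is minimizing. Theorem \ref{T3}(ii) gives a saddle between them. A stable saddle is not strictly stable, so by Lemma \ref{Lsard} this saddle has Morse index one.
\end{proof}

\end{document}
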